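\documentclass{amsart}
\usepackage[margin=95pt]{geometry}
\usepackage[round,authoryear]{natbib}
\usepackage[hidelinks]{hyperref}
\usepackage{amssymb}
\allowdisplaybreaks

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\Nm}{Norm}
\DeclareMathOperator{\re}{Re}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Sums of five cube-full numbers]{Every large integer is the sum of\\ five cube-full numbers}
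\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Five cubes are expected to suffice for every large integer, but the best
published result still requires seven. We show that five are enough if very
small coefficients are permitted. Every large integer $N$ can be written in
positive integers as
\[
N=x_1^3+x_2^3+c\,x_3^3+d\,(x_4^3+x_5^3),\qquad c\in\{1,5,25\},\qquad
d\le \exp\left(10(\log\log N)^3\right).
\]
All five summands can be taken to be cube-full. This comes within one summand
of a conjecture of Erd\H{o}s and Ivi\'c. The recently announced zero-free
half-plane for Hecke $L$-functions allows us to take $c=1$.
\end{abstract}
\maketitle

\section{Historical Introduction}

On the strength of Dase's tables, \citet{Jacobi} suggested that seven
non-negative cubes represent every integer beyond $454$, that six represent
every integer beyond $8042$, and that five represent every sufficiently large
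integer. \citet{Linnik} proved that seven cubes suffice from some point on, and
\citet{Watson} found a much shorter proof. The first of Jacobi's three
statements was finally established in full by \citet{Siksek}. Four cubes are
enough for almost all integers, by a theorem of \citet{Davenport}. For
\emph{all} large integers, however, no published result improves on Linnik's
seven.

\bigskip

Each of the two known methods has a good reason for needing so many variables.
Linnik, Watson and Siksek group six of the cubes into pairs, in the manner of
\citet{Maillet}, and obtain a ternary quadratic form. The seventh cube is spent
on a congruence. With five cubes the same procedure leaves a \emph{binary}
quadratic form, whose values have density zero. In the circle method, even
square-root cancellation on the minor arcs gives an error of size $N^{s/6}$ for
$s$ cubes, against a main term of size $N^{s/3-1}$, and so is useful only for
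$s\ge 7$.

\bigskip

A positive integer is called \textbf{$r$-full} if it is divisible by the $r$-th
power of each of its prime factors. There are only $O(X^{1/r})$ such integers
up to $X$, so they are no denser than the $r$-th powers, up to a constant.
Erd\H{o}s and Ivi\'c conjectured that every large integer is a sum of at most
$r+1$ numbers that are $r$-full; see \citet[Problem 1107]{Bloom}.
\citet{HB} proved this for $r=2$. For $r=3$, where one speaks of
\textbf{cube-full} numbers, \citet{Beyer} has recently shown that three
summands are not enough. The only upper bound that we have found in the
literature is the bound seven inherited from Linnik's theorem.

\medskip

In this paper we obtain a theorem with five variables.

\begin{thm}\label{thm:full}
Every sufficiently large integer is the sum of five cube-full numbers.
\end{thm}

Our summands are in fact very close to being cubes. Theorem~\ref{thm:full} is
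an immediate consequence of the following.

\begin{thm}\label{thm:main}
Every sufficiently large integer $N$ has a representation
\begin{equation}\label{eqn:main}
N=x_1^3+x_2^3+c\,x_3^3+d\,(x_4^3+x_5^3)
\end{equation}
in positive integers, where
\[
c\in\{1,5,25\},\qquad d\le \exp\left(10(\log\log N)^3\right),\qquad
5\mid x_3,\qquad d\mid x_4,\qquad d\mid x_5 .
\]
\end{thm}

The proof of Theorem~\ref{thm:main} uses only classical results. The
coefficient $c$ is there to guarantee that $N/c$ is a cube modulo many small
primes. It can be removed by appealing to the following statement, which is the
main theorem of the recent preprint \citet{OpenAI}; see also
\citet[Theorem 13.1]{Liu}.
\begin{enumerate}
\item[(Z)] No Hecke $L$-function of finite order over $\Q(\sqrt{-3})$ has a
zero with $\re s>7/8$.
\end{enumerate}

\begin{thm}\label{thm:cone}
Granting \textup{(Z)}, we may take $c=1$ in Theorem~\ref{thm:main}. In
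particular, every sufficiently large integer is then the sum of three positive
cubes and two cube-full numbers.
\end{thm}

Jacobi's five cubes conjecture asks for $c=d=1$ in \eqref{eqn:main}. We do not
prove this, nor do we reach the four cube-full summands conjectured by
Erd\H{o}s and Ivi\'c.

\medskip

Several ideas in the proof are borrowed. The use of one cube to satisfy a
congruence modulo $m\approx N^{1/3}$ is taken from the seven cubes theorem. The
need to make the resulting cube root fall in a short interval is the central
concern of \citet{Siksek}. We meet it differently, through the equidistribution
that comes from the Chinese Remainder Theorem, as in \citet{Hooley} and
\citet{KS}. \citet{HB} chose his quadratic form to suit the integer being
represented, and \citet{GS} study this for binary forms. \citet{Ding} exploit
the binary form attached to two pairs of cubes in their recent work on eight
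cubes of primes. Random products of prime ideals are used to cover class groups
in \citet{BF}, and our use of the large sieve follows \citet{LinnikLS}.

\section{The Main Criterion}\label{sec:criterion}

Throughout, $N$ is the integer to be represented, and $b\in\{1,2\}$ is defined
by $b\equiv N\pmod 2$. In this section $K$ is a positive integer and $P$ is an
odd squarefree positive integer. We call a pair $(a,d)$ of positive integers
\textbf{admissible} for $K$ and $P$ if
\begin{enumerate}
\item[(i)] $a^3+d=K$;
\item[(ii)] $a=b\alpha s$, where $\alpha$ is a prime not dividing $2P$, and $s$
is a positive integer with $sd\mid P$;
\item[(iii)] $\alpha s\equiv d\equiv 1\pmod 4$.
\end{enumerate}
For such a pair, $ad$ is squarefree, coprime to $K$, and congruent to $1$ or
$2$ modulo $4$. Thus $\Q(\sqrt{-ad})$ has ring of integers $\Z[\sqrt{-ad}]$ and
discriminant $-4ad$. Moreover,
\begin{equation}\label{eqn:Ktwo}
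K\equiv 2\pmod 4\quad\text{if $b=1$},\qquad\qquad
K\equiv d\pmod 8\quad\text{if $b=2$}.
\end{equation}
We say that a positive integer $Q$ \textbf{saturates} an imaginary quadratic
field if every square in its class group contains an integral ideal of norm
$Q^2$.

\begin{lem}\label{lem:binary}
Let $(a,d)$ be admissible, and let $k\equiv K\pmod{16P}$ be a positive integer.
Suppose that
\begin{enumerate}
\item[(iv)] $\leg{-ad}{p}=1$ for every prime $p$ that divides $k$ but not $2K$;
\item[(v)] $Q$ saturates $\Q(\sqrt{-ad})$.
\end{enumerate}
Then there are integers $u$, $v$ with $au^2+dv^2=Q^2k$.
\end{lem}
\begin{proof}
We first show that the form $au^2+dv^2$ represents $k$ over $\Q$. It does so
over $\R$, and over $\Q_p$ for $p\nmid 2adk$. Suppose $p\mid k$ and
$p\nmid 2ad$. Then $-ad$ is a square modulo $p$: this is (iv) if $p\nmid K$,
while $-ad\equiv a^4\pmod p$ if $p\mid K$. So the form is isotropic over
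$\Q_p$, and represents $k$. Suppose next that $p\mid 2sd$. From
$k\equiv K\pmod{16P}$, $\gcd(K,ad)=1$ and \eqref{eqn:Ktwo}, we see that $k/K$
is a square in $\Q_p$. As
\[
K=a\cdot a^2+d\cdot 1^2,
\]
the form again represents $k$ over $\Q_p$. The only place left is $\alpha$,
where solubility follows from Hilbert's reciprocity law. The Hasse--Minkowski
theorem now gives $\xi\in\Q(\sqrt{-ad})$ of norm $ak$.

Let $\fa=a\Z+\sqrt{-ad}\,\Z$, an ideal of norm $a$. The fractional ideal
$\xi\fa^{-1}$ has norm $k$. Hence inert primes divide $k$ to even powers, and
there is an integral ideal $\fk$ of norm $k$. The fractional ideal
$\xi(\fa\fk)^{-1}$ has norm $1$, so it has the shape $\fb/\overline{\fb}$ and
lies in the class of $\fb^2$. By (v) this class contains an integral ideal
$\fq$ of norm $Q^2$. Thus $\fa\fk\fq$ is principal. A generator belongs to
$\fa$, so may be written as $au+v\sqrt{-ad}$ with $u$, $v\in\Z$. Taking norms
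completes the proof.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $Q$ be an odd positive integer, and write $G=PQ$. Let $c$, $z$, $m$, $k$ be
positive integers, with $m$ an odd multiple of $G$, such that
\begin{equation}\label{eqn:setup}
4(N-cz^3)=Km^3+3mG^2k,\qquad G^2k<m^2,\qquad k\equiv K\pmod{16G}.
\end{equation}
Suppose some admissible pair $(a,d)$ satisfies \textup{(iv)} and \textup{(v)}.
Then \eqref{eqn:main} has a solution in positive integers with $x_3=z$,
$d\mid x_4$ and $d\mid x_5$.
\end{prop}
\begin{proof}
Multiplying the solution in Lemma~\ref{lem:binary} by $P$, we obtain
\[
au^2+dv^2=G^2k,\qquad P\mid u,\qquad P\mid v.
\]
If $b=1$, then $u^2+v^2\equiv 2\pmod 4$ by (iii) and \eqref{eqn:Ktwo}, so $u$
and $v$ are odd. If $b=2$, then $au^2+dv^2\equiv d\pmod 8$ and
$a\equiv 2\pmod 4$, so $v$ is odd and $u$ is even. In either case
\[
x_1=\frac{am+u}{2},\qquad x_2=\frac{am-u}{2},\qquad
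x_4=\frac{m+v}{2},\qquad x_5=\frac{m-v}{2}
\]
are integers. They are positive, since $G^2k<m^2$ forces $|u|$, $|v|<m$. The
odd number $d$ divides $m$ and $v$, and hence divides $x_4$ and $x_5$. Finally,
\[
4\left(x_1^3+x_2^3+d(x_4^3+x_5^3)\right)=(a^3+d)m^3+3m(au^2+dv^2)=4(N-cz^3).
\qedhere
\]
\end{proof}

The integer $k$ in \eqref{eqn:setup} has size $N^{2/3+o(1)}$, and we have no
way of controlling how its large prime factors split in a given quadratic
field. The point of the criterion is that \eqref{eqn:setup} involves $a$ and
$d$ only through $K$. If one value of $K$ has many admissible pairs, then we
may solve \eqref{eqn:setup} first, and afterwards choose the field to suit the
prime factors of $k$.

\section{Plan for the paper}\label{sec:plan}

From now on $N$ is sufficiently large, and
\[
L=\log N,\qquad \ell=\log\log N,\qquad B=\exp(\ell^{3/2}).
\]
All implied constants are absolute, and $o(1)$ refers to $N\to\infty$. We write
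$e(\theta)=\exp(2\pi i\theta)$, and $\|\theta\|$ for the distance from $\theta$
to the nearest integer.

The data in Proposition~\ref{prop:criterion} are chosen in the following order.
Section~\ref{sec:saturate} finds a single $Q$ that saturates all the fields we
shall need. Section~\ref{sec:family} finds $P$ and $K$ for which a large
proportion of the primes $\alpha$ in some dyadic interval occur in admissible
pairs. In Section~\ref{sec:bad} we deduce that (iv) can be satisfied whenever
$k$ has few prime factors and avoids a small set $\cE$ of primes.
Section~\ref{sec:roots} solves \eqref{eqn:setup} with such a $k$. The theorems
are deduced in Section~\ref{sec:proof}.

The sizes matter. In Section~\ref{sec:roots} we have about
$\exp(\gamma L/\ell)$ values of $z$ to choose from, where $\gamma$ is a small
positive constant. We therefore need $K$, $G$ and $\#\cE$ all to be
$\exp(o(L/\ell))$.

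\section{Saturating Class Groups}\label{sec:saturate}

\begin{prop}\label{prop:saturate}
There are a prime $p_0\ge 5$ and a positive integer $Q\le\exp(L^{1/2})$ with the
following properties. Every prime factor of $Q$ is $\equiv 2\pmod 3$ and does
not divide $10N$. Moreover, $Q$ saturates every imaginary quadratic field whose
discriminant $\Delta$ satisfies
\begin{equation}\label{eqn:disc}
|\Delta|\le\exp(\ell^4),\qquad \gcd(\Delta,3p_0)=1.
\end{equation}
\end{prop}
\begin{proof}
By the Landau--Page theorem, there is an absolute constant $c_0>0$ such that at
most one real primitive Dirichlet character of conductor $\le 3\exp(\ell^4)$
has an $L$-function with a real zero exceeding $1-c_0/\ell^4$. As $N$ is large,
the conductor of such a character cannot divide $24$, and so it has a prime
factor $p_0\ge 5$. If there is no such character, let $p_0=5$.

Let $F$ be an imaginary quadratic field satisfying \eqref{eqn:disc}. Let
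$\lambda$ be the Hecke character of $F$ obtained by composing the non-trivial
character modulo $3$ with the norm. It is ramified above $3$, since
$3\nmid\Delta$. Let $x=\exp(L^{1/4})$. We claim that
\begin{equation}\label{eqn:pit}
\sum_{x<\Nm\fq\le 2x}\chi(\fq)=\left(\delta_\chi+o(1)\right)\frac{x}{\log x}
\end{equation}
uniformly, whenever $\chi$ or $\chi\lambda$ is a class group character of $F$.
Here $\fq$ runs over prime ideals, and $\delta_\chi$ is $1$ if $\chi$ is trivial
and $0$ otherwise.

To see this, we use the classical prime ideal theorem for Hecke characters
\citep[Theorems 5.13 and 5.35]{IK}. As $\log|\Delta|\le\sqrt{\log x}$, it gives
\[
\sum_{\Nm\fq\le x'}\chi(\fq)\log\Nm\fq
=\delta_\chi x'+O\left(x^{\beta}+x\exp(-c_1\sqrt{\log x})\right)
\qquad (x\le x'\le 2x).
\]
Here $c_1>0$ is absolute, and the term $x^\beta$ occurs only if $\chi$ is real
and $L(s,\chi)$ has an exceptional real zero $\beta$. For real $\chi$, genus
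theory expresses $L(s,\chi)$ as a product of two Dirichlet $L$-functions with
real characters of conductor dividing $3\Delta$. As $p_0\nmid 3\Delta$, we have
$\beta\le 1-c_0/\ell^4$. This proves \eqref{eqn:pit}.

\medskip

Let $\cQ$ be the set of primes $q\in(x,2x]$ with $q\equiv2\pmod 3$ and
$q\nmid N$. These are unramified in $F$. To each $q\in\cQ$ we attach a random
ideal of norm $q^2$. If $q$ is inert, it is $(q)$. If $(q)=\fq\overline{\fq}$,
it is $\fq^2$, $(q)$ or $\overline{\fq}^2$, with probabilities $1/4$, $1/2$,
$1/4$. The expected value of a class group character $\psi$ at this ideal is
\[
f_\psi(q)=\begin{cases}
1 & \text{if $q$ is inert},\\
\left(1+\re\psi^2(\fq)\right)/2 & \text{if $q$ splits}.
\end{cases}
\]
Note that $0\le f_\psi(q)\le 1$. Suppose $\psi^2\ne1$. Applying
\eqref{eqn:pit} to $1$, $\lambda$, $\psi^2$ and $\psi^2\lambda$, we find that
the mean of $f_\psi$ over $\cQ$ is $3/4+o(1)$, and so is at most $4/5$.

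Let $t=\lceil 20\ell^4\rceil$. There are at most $\exp(2\ell^4)$ pairs
$(F,\psi)$, and $\exp(2\ell^4)(4/5)^t<1$. By averaging over $\cQ^t$, there are
$q_1,\dotsc,q_t\in\cQ$, not necessarily distinct, such that
\begin{equation}\label{eqn:small}
\sum_{\psi^2\ne 1}\ \prod_{i=1}^t f_\psi(q_i)<1
\end{equation}
for all $F$ simultaneously. Let $Q=q_1\cdots q_t$, so that
$\log Q\ll \ell^4L^{1/4}$. Choose the random ideals attached to
$q_1,\dotsc,q_t$ independently. Their product has norm $Q^2$. It lies in a
given class $C$ with probability
\[
\frac{1}{h}\sum_{\psi}\overline{\psi(C)}\prod_{i=1}^t f_\psi(q_i),
\]
where $h$ is the class number. If $C$ is a square, then every $\psi$ with
$\psi^2=1$ contributes $1$ to the sum. The probability is therefore positive by
\eqref{eqn:small}.
\end{proof}

\section{Many Admissible Pairs}\label{sec:family}

\begin{prop}\label{prop:family}
There are positive integers $P$, $K$, a real number $H\ge\exp(\ell^3)$, and a
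set $\cA$ of primes in $(H,2H]$, such that
\begin{enumerate}
\item[(a)] $P$ is a product of $\lceil L/\ell^4\rceil$ distinct primes, each of
which is at most $200L$, is $\equiv 29\pmod{60}$, and does not divide $p_0N$;
\item[(b)] $K\le\exp(10\ell^3)$, $\;15\mid K$, and $K\equiv N+1\pmod 2$;
\item[(c)] $\#\cA\ge H/B$ and $p_0\notin\cA$;
\item[(d)] each $\alpha\in\cA$ is the prime in \textup{(ii)} for some pair
$(a_\alpha,d_\alpha)$ that is admissible for $K$ and $P$.
\end{enumerate}
\end{prop}

We shall choose $s$ and $d$ at random, and show that for most $\alpha$ the
numbers $(b\alpha s)^3+d$ are spread over a substantial part of an interval.
Some $K$ must then be hit for many $\alpha$.

\subsection{Random products}
Let $w=2\lceil\ell^2/2\rceil$ and $n=9w+1$, so that $w$ is even and $n$ is odd.
The interval $(100L,200L]$ contains $(100/16+o(1))L/\ell$ primes
$\equiv29\pmod{60}$, and at most $L/\ell+1$ of them divide $p_0N$. It is covered
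by at most $n$ intervals $(y,(1+1/n)y]$ with $100L\le y\le 200L$. So we may fix
such a $y$, and a set $\cS\subset(y,(1+1/n)y]$ of $\lceil L/\ell^4\rceil$ primes
as in (a). Let $P$ be their product.

For $1\le i\le n$, let $\nu_i$ be the distribution of a product of $i$
independent, uniformly chosen elements of $\cS$. Let $\Lambda=\ell^7$, so that
$n\le ny/\#\cS\le\Lambda$. Then $\nu_i$ is supported in $[y^i,3y^i]$, and
\begin{equation}\label{eqn:nu}
\sum_x\nu_i(x)^2\le\max_x\nu_i(x)\le\frac{i!}{(\#\cS)^i}\le\frac{\Lambda^i}{y^i}.
\end{equation}
Write $\widehat{\nu}_i(\theta)=\sum_x\nu_i(x)e(x\theta)$. Put
\[
S=y^w,\qquad H=S^2,\qquad D=y^n=y(HS)^3,\qquad R=\Lambda^n.
\]
Thus $\log S\sim\ell^3$, $\log D\sim 9\ell^3$ and
$\log R\asymp\ell^2\log\ell$. In particular, $y\le R=S^{o(1)}$.

Let $\cA_0$ be the set of primes $\alpha\in(H,2H]$ with $\alpha\ne p_0$,
$\alpha\equiv1\pmod 4$ and $b\alpha\equiv1\pmod{15}$. Then
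$\#\cA_0\gg H/\log H$. Define
\[
g_x(\theta)=\sum_s\nu_w(s)\,e\left((bxs)^3\theta\right),\qquad
\Phi(\theta)=\frac{1}{\#\cA_0}\sum_{\alpha\in\cA_0}|g_\alpha(\theta)|^2 .
\]

\subsection{Minor and major arcs}
For $T\ge1$, let $\fM(T)$ be the set of $\theta\in\R/\Z$ that lie within $T/D$
of a rational number with denominator at most $T$.

\begin{lem}\label{lem:minor}
There is an absolute constant $C\ge1$ such that $\Phi(\theta)\le1/R$ for all
$\theta\notin\fM(R^C)$.
\end{lem}
\begin{proof}
We use Weyl's inequality in the following form \citep[Lemma 4.4]{GT}. Let
$0<\delta<1/2$, and suppose the mean of $e(\phi x^3)$ over $M$ consecutive
integers $x$ has modulus at least $\delta$. Then
$\|q\phi\|\le\delta^{-O(1)}M^{-3}$ for some positive integer
$q\le\delta^{-O(1)}$.

Suppose $\Phi(\theta)>1/R$. Then the mean of $|g_x(\theta)|^2$ over all integers
$x\in(H,2H]$ is at least $R^{-3}$. We expand the square, and let $s$, $s'$ be
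independent with distribution $\nu_w$. With probability at least $R^{-4}$, the
mean over $x$ of $e(b^3\theta(s^3-s'^3)x^3)$ has modulus at least $R^{-4}$. We
apply Weyl's inequality, and fix $s'$ and $q$ by the pigeonhole principle. In
view of \eqref{eqn:nu}, we obtain a positive integer $q\le R^{O(1)}$, an integer
$s'\in[S,3S]$ and a set $\cT$ of integers in $[S,3S]$, such that
$\#\cT\ge SR^{-O(1)}$ and
\begin{equation}\label{eqn:recurrent}
\|\phi\,(s^3-s'^3)\|\le R^{O(1)}H^{-3}\qquad(s\in\cT),
\end{equation}
where $\phi=qb^3\theta$.

The set $\cT$ contains distinct elements $s_1,\dotsc,s_4$ lying within
$R^{O(1)}$ of each other. Let $V=\prod_{i<j}|s_i-s_j|$, so that
$V\le R^{O(1)}$. By Lagrange interpolation,
\[
V=\sum_{i=1}^4\frac{V}{\prod_{j\ne i}(s_i-s_j)}\,(s_i^3-s'^3),
\]
and the coefficients on the right are integers of size at most $V$. Hence
$\|V\phi\|\le R^{O(1)}H^{-3}$ by \eqref{eqn:recurrent}.

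Now choose $s\in\cT$ with $|s-s'|\ge\#\cT/3$. Then
$S^3R^{-O(1)}\le|s^3-s'^3|\le27S^3$. As $H=S^2$, we have
$\|V\phi\|\cdot|s^3-s'^3|<1/2$, and so
\[
\|V\phi\|\cdot|s^3-s'^3|=\|V\phi\,(s^3-s'^3)\|\le R^{O(1)}H^{-3}.
\]
It follows that $\|Vqb^3\theta\|\le R^{O(1)}(HS)^{-3}\le R^{O(1)}/D$. Thus
$\theta\in\fM(R^C)$ for a suitable $C$.
\end{proof}

Parseval's identity and \eqref{eqn:nu} bound the integral of
$|\widehat{\nu}_n|^2$ over the whole circle by $R/D$. The factor $R$ is too
large for our purposes, but on the major arcs we can do better.

\begin{lem}\label{lem:major}
Let $T=R^C$. Then
\[
\int_{\fM(T)}|\widehat{\nu}_n(\theta)|^2\,d\theta
\le\frac{\exp\left(O(\ell\log^2\ell)\right)}{D}.
\]
\end{lem}
\begin{proof}
Let $j$ be the least integer for which $U=y^j$ is at least $10T^3$. Then
$j\ll\ell\log\ell$, and so $j<n$. For $q\le T$ put
\[
I(q)=\sum_{h\in(\Z/q\Z)^*}\ \int_{|\beta|\le 3T/U}
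|\widehat{\nu}_j(h/q+\beta)|^2\,d\beta .
\]
The arcs appearing here, for all $q\le T$, are disjoint because $6T/U<T^{-2}$.
By Parseval and \eqref{eqn:nu},
\begin{equation}\label{eqn:Isum}
\sum_{q\le T}I(q)\le\Lambda^j/U.
\end{equation}

Fix $q\le T$. We have
$\widehat{\nu}_n(\theta)=\sum_x\nu_{n-j}(x)\widehat{\nu}_j(x\theta)$, where
$D/U\le x\le 3D/U$. We sort the terms according to $g=\gcd(x,q)$. As $q<y^j$,
it has fewer than $j$ prime factors in $\cS$, counted with multiplicity, and so
at most $2^j$ values of $g$ occur. Let $\pi_g=\sum_{g\mid x}\nu_{n-j}(x)$. Two
applications of Cauchy's inequality give
\[
|\widehat{\nu}_n(\theta)|^2\le 2^j\sum_{g\mid q}\pi_g
\sum_{\gcd(x,q)=g}\nu_{n-j}(x)\,|\widehat{\nu}_j(x\theta)|^2 .
\]
Suppose $\gcd(x,q)=g$. As $h$ runs through $(\Z/q\Z)^*$, the number $hx/q$ runs
modulo $1$ through reduced fractions with denominator $q/g$, each at most $g$
times. Substituting $\beta$ for $x\beta$ in the integral, we obtain
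\[
\sum_{h\in(\Z/q\Z)^*}\ \int_{|\beta|\le T/D}
|\widehat{\nu}_n(h/q+\beta)|^2\,d\beta
\le\frac{2^jU}{D}\sum_{g\mid q}g\,\pi_g^2\,I(q/g).
\]
We sum over $q\le T$ and use \eqref{eqn:Isum}. This gives
\[
\int_{\fM(T)}|\widehat{\nu}_n(\theta)|^2\,d\theta
\le\frac{(2\Lambda)^j}{D}\sum_{g\le T}g\,\pi_g^2 .
\]
If $g\le T$ and $\pi_g\ne0$, then $g$ is a product of $i$ elements of $\cS$ for
some $0\le i<j$. Given $i$, there are at most $(\#\cS)^i$ such $g$, and each
satisfies $g\le3y^i$ and $\pi_g\le(n/\#\cS)^i$. Hence
\[
\sum_{g\le T}g\,\pi_g^2\le3\sum_{0\le i<j}\left(\frac{n^2y}{\#\cS}\right)^i
\ll\Lambda^{2j}.
\]
The lemma follows, as $j\log\Lambda\ll\ell\log^2\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
Let $s$ and $d$ be independent, with distributions $\nu_w$ and $\nu_n$. For
$\alpha\in\cA_0$, let $\mu_\alpha$ be the distribution of $(b\alpha s)^3+d$. It
is supported in $[1,4D]$, since $d\le 3D$ and
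$(b\alpha s)^3\le(12HS)^3\le D$. We split the circle into $\fM(R^C)$ and its
complement. As $\Phi\le1$, Lemmas~\ref{lem:minor} and~\ref{lem:major} together
with \eqref{eqn:nu} give
\[
\frac{1}{\#\cA_0}\sum_{\alpha\in\cA_0}\sum_x\mu_\alpha(x)^2
=\int_0^1|\widehat{\nu}_n(\theta)|^2\,\Phi(\theta)\,d\theta\le\frac{B_1}{D},
\qquad B_1=\exp\left(O(\ell\log^2\ell)\right).
\]
Thus $\sum_x\mu_\alpha(x)^2\le2B_1/D$ for at least half of the
$\alpha\in\cA_0$.

For each such $\alpha$, let $\cK_\alpha$ be the set of values of
$(b\alpha s)^3+d$ that arise with $sd$ squarefree. The probability that $sd$ is
not squarefree is at most $(w+n)^2/\#\cS$, so $\mu_\alpha(\cK_\alpha)\ge1/2$. By
Cauchy's inequality, $\#\cK_\alpha\ge D/(8B_1)$. Therefore some integer
$K\le4D$ belongs to at least $\#\cA_0/(64B_1)$ of the sets $\cK_\alpha$. Let
$\cA$ be the set of the corresponding $\alpha$. Then $\#\cA\ge H/B$, which
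gives (c).

For $\alpha\in\cA$ we have $K=(b\alpha s)^3+d$ with $sd\mid P$. As $w$ is even
and $n$ is odd, $s\equiv1$ and $d\equiv29\pmod{60}$. The definition of $\cA_0$
now shows that $(b\alpha s,d)$ is admissible, that
$K\equiv1+29\equiv0\pmod{15}$, and that $K\equiv b+1\pmod 2$. This gives (b)
and (d).
\end{proof}

\section{Bad Moduli}\label{sec:bad}

We keep the notation of Proposition~\ref{prop:family}.

\begin{prop}\label{prop:bad}
There is a set $\cE$ of at most $\exp(L/\ell^{5/4})$ primes with the following
property. Let $r\le\ell^{5/4}$, and let $p_1,\dotsc,p_r$ be distinct primes that
neither divide $2P$ nor belong to $\cE$, with $p_1\cdots p_r\le N$. Then there
is some $\alpha\in\cA$ such that
\[
\leg{-a_\alpha d_\alpha}{p_i}=1\qquad(1\le i\le r).
\]
\end{prop}
\begin{proof}
Call a squarefree integer $g$ \textbf{bad} if $1<g\le N$, $\gcd(g,2P)=1$ and
\[
\left|\sum_{\alpha\in\cA}\leg{-a_\alpha d_\alpha}{g}\right|\ge\frac{\#\cA}{B}.
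\]
To count the bad $g$, we first fix the values of the Jacobi symbols
$\leg{-1}{g}$, $\leg{2}{g}$ and $\leg{p}{g}$ for all $p\mid P$. There are
$\exp(O(L/\ell^4))$ ways of doing so. By (ii), we then have
\[
\leg{-a_\alpha d_\alpha}{g}=\sigma_\alpha\leg{\alpha}{g},
\]
where the signs $\sigma_\alpha$ do not depend on $g$. Let
$j=\lceil2L/\log H\rceil$, so that $j\ll L/\ell^3$ and $(2H)^j\ge N^2$. Write
\[
\left(\sum_{\alpha\in\cA}\sigma_\alpha\leg{\alpha}{g}\right)^j
=\sum_{x\le(2H)^j}\beta_x\leg{x}{g}.
\]
By unique factorization $|\beta_x|\le j!$, and so
$\sum_x\beta_x^2\le j!\,(\#\cA)^j$. The symbol $\leg{\cdot}{g}$ is a primitive
character modulo $g$. The large sieve \citep[Theorem 7.13]{IK} gives
\[
\sum_{g\le N}\ \sum_{\substack{\chi\bmod g\\ \text{primitive}}}
\Bigl|\sum_{x\le(2H)^j}\beta_x\chi(x)\Bigr|^2
\le\left(N^2+(2H)^j\right)\sum_x\beta_x^2\le 2\,(2Hj\cdot\#\cA)^j .
\]
Each bad $g$ with the chosen symbols contributes at least $(\#\cA/B)^{2j}$. As
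$\#\cA\ge H/B$, there are at most $2(2jB^3)^j$ of them. The total number of bad
$g$ is therefore $\exp(O(L/\ell^{3/2}))$. Let $\cE$ consist of the least prime
factors of the bad $g$.

Now let $p_1,\dotsc,p_r$ be as in the statement. No divisor of $p_1\cdots p_r$
is bad, and so
\[
\sum_{\alpha\in\cA}\ \prod_{i=1}^r\left(1+\leg{-a_\alpha d_\alpha}{p_i}\right)
\ge\#\cA\cdot\left(1-\frac{2^r}{B}\right)\ge\frac{\#\cA}{2}>r2^r.
\]
The $\alpha$ that are among the $p_i$ contribute at most $r2^r$, so the product
is non-zero for some other $\alpha$. For this $\alpha$ none of the symbols
vanishes, and hence they all equal $1$.
\end{proof}

\section{Cube Roots in a Short Interval}\label{sec:roots}

We call $c\in\{1,5,25\}$ \textbf{suitable} if there are at least $L$ primes
$p\in(L^{20},2L^{20}]$ for which the congruence $cz^3\equiv N\pmod p$ has three
solutions. Such primes are $\equiv1\pmod 3$ and do not divide $N$.

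\begin{lem}\label{lem:suitable}
At least one of $1$, $5$, $25$ is suitable.
\end{lem}
\begin{proof}
We apply Chebotarev's theorem to the fixed field $\Q(\sqrt{-3},\sqrt[3]{5})$.
It gives $\gg L^{20}/\ell$ primes $p\equiv1\pmod 3$ in $(L^{20},2L^{20}]$ modulo
which $5$ is not a cube. At most $L$ of them divide $N$. For each of the others,
one of $N$, $N/5$, $N/25$ is a non-zero cube modulo $p$.
\end{proof}

\begin{prop}\label{prop:roots}
Let $c$ be suitable. Let $K$ be a positive multiple of $15$ with
$K\equiv N+1\pmod 2$. Let $G$ be a positive integer whose prime factors are
$\equiv2\pmod 3$ and do not divide $10N$. Let $\cE$ be a set of primes, and
suppose that
\[
K,\ G,\ \#\cE\ \le\ \exp(L/\ell^{5/4}).
\]
Then there are positive integers $z$, $m$, $k$ satisfying \eqref{eqn:setup},
with $5\mid z$ and $m$ an odd multiple of $G$, such that the primes dividing $k$
but not $2K$ are $O(\ell)$ in number and do not belong to $\cE$.
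\end{prop}

The proof occupies the rest of this section. Let
$t=\lfloor L/(2000\ell)\rfloor$, and let $M$ be a product of $t$ of the primes
in the definition of suitability. Then $M\le N^{1/50}$, and the congruence
$cz^3\equiv N\pmod M$ has
\[
Z=3^t
\]
solutions. Note that $\log Z\asymp L/\ell$. Thus $K$, $G$, $\#\cE$ and $L$ are
all at most $Z^{o(1)}$. Let
\[
Y=\frac{(N/K)^{1/3}}{2MG},
\]
so that $Y\ge N^{1/4}$. We shall take $m=MG\varpi$ for a prime
$\varpi\in(Y,2Y]$. The role of $\varpi$ is to scatter the $Z$ cube roots.

\begin{lem}\label{lem:equi}
There is a prime $\varpi\in(Y,2Y]$, with $\varpi\equiv2\pmod 3$, $\varpi\nmid N$
and $\varpi\notin\cE$, which has the following property. Let $M'$ be either $M$
or $M/p$ for a prime $p\mid M$, and let $Z'$ be $Z$ or $Z/3$ accordingly. Let
$q$ be a positive integer coprime to $M'$, with $q\le Z^{1/20}$ or $q\in\cE$,
and write $W=240G^4\varpi q$. Then, for every bounded interval $I$ and every
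integer $z_0$,
\[
\#\{z\in I\cap\Z\;:\;cz^3\equiv N\ (\mathrm{mod}\ M'),\;\;
z\equiv z_0\ (\mathrm{mod}\ W)\}
=\frac{Z'\,|I|}{M'W}+O(Z^{9/10}).
\]
\end{lem}
\begin{proof}
Note that $\gcd(W,M')=1$. The integers being counted fill $Z'$ classes modulo
$M'W$, one for each root $\rho$ of $c\rho^3\equiv N\pmod{M'}$. On the class
belonging to $\rho$ we have
\[
\frac{z}{M'W}\equiv\frac{\rho\,\overline{W}}{M'}+\frac{z_0\overline{M'}}{W}\pmod 1,
\]
where the bars denote inverses modulo the respective denominators. Let
$\Sigma(x)=\sum_\rho e(\rho x/M')$. By the Erd\H{o}s--Tur\'an inequality, the
error term in the lemma is
\[
\ll Z^{9/10}+\sum_{1\le h\le Z^{1/10}}\frac{|\Sigma(h\overline{W})|}{h},
\]
uniformly in $I$ and $z_0$. It is therefore enough to find $\varpi$ such that
$\Sigma(h\overline{W})\ll LZ^{5/8}$ for all the relevant triples $(M',q,h)$.

Fix such a triple. By orthogonality,
\[
\sum_{x\bmod M'}|\Sigma(hx)|^2
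=M'\cdot\#\{(\rho,\rho')\;:\;h\rho\equiv h\rho'\ (\mathrm{mod}\ M')\}\le M'Zh .
\]
The class of $\overline{W}$ modulo $M'$ determines that of $\varpi$, and each
class contains at most $2Y/M'$ integers from $(Y,2Y]$. Hence
\[
\sum_{\varpi}|\Sigma(h\overline{W})|^2\le2YZ^{11/10}.
\]
There are $O(LZ^{3/20})$ triples, and $\gg Y/L$ primes $\varpi\in(Y,2Y]$
satisfying the first three conditions of the lemma. So for one of these primes
the sum of $|\Sigma(h\overline{W})|^2$ over all triples is $O(L^2Z^{5/4})$, as
required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:roots}]
Fix $\varpi$ as in Lemma~\ref{lem:equi}, and let $m=MG\varpi$. Then
$\gcd(m,30)=1$ and $N/8<Km^3\le N$. Let
\[
f(z)=4(N-cz^3)-Km^3 .
\]
The integer $k=f(z)/(3mG^2)$ is positive and satisfies \eqref{eqn:setup}
provided that
\begin{equation}\label{eqn:fconds}
0<f(z)<3m^3,\qquad f(z)\equiv3mG^2K\pmod{48mG^3}.
\end{equation}
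The first condition defines an interval $I\subset(0,N^{1/3})$. On it
$f'(z)\ll N^{2/3}$, and so
\[
|I|\gg m^3N^{-2/3}\gg m/K.
\]

We solve the congruence in \eqref{eqn:fconds} modulo each of the coprime factors
in $48mG^3=16\cdot3\cdot G^4\varpi\cdot M$.
\begin{itemize}
\item Modulo $16$ it is equivalent to
$cz^3\equiv N-Km(m^2+3G^2)/4\pmod 4$. Here $(m^2+3G^2)/4$ and $N-K$ are odd. So
the right-hand side is odd, and there is a solution.
\item Modulo $3$ it reads $cz\equiv N$, which has a solution.
\item Modulo $G^4\varpi$ it asks for a cube root of a unit, because every prime
factor of $G\varpi$ divides $m$ but not $10N$. These primes are
$\equiv2\pmod 3$, so there is a solution.
\item Modulo $M$ it reads $cz^3\equiv N$.
\end{itemize}
Choose $z_0$ modulo $240G^4\varpi$ that is divisible by $5$ and satisfies the
first three of these. Let
\[
\cZ=\{z\in I\cap\Z\;:\;cz^3\equiv N\ (\mathrm{mod}\ M),\;\;
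z\equiv z_0\ (\mathrm{mod}\ 240G^4\varpi)\},
\qquad
X=\frac{Z\,|I|}{240mG^3}.
\]
Every $z\in\cZ$ satisfies \eqref{eqn:fconds}, and
$X\gg Z/(KG^3)\ge Z^{1-o(1)}$.

\medskip

We now sift $\cZ$. Let $\omega(q)$ be the number of roots of $f$ modulo $q$.
This is multiplicative, and $\omega(p)\le3$ for primes $p\ge7$. For
$q\le Z^{1/20}$ or $q\in\cE$, with $q$ coprime to $30m$, Lemma~\ref{lem:equi}
gives
\begin{equation}\label{eqn:level}
\#\{z\in\cZ\;:\;q\mid f(z)\}=\frac{\omega(q)}{q}X+O\left(\omega(q)Z^{9/10}\right).
\end{equation}
We apply the fundamental lemma of the sieve \citep[Lemma 6.3]{IK}, in dimension
$3$ and with level $Z^{1/20}$. Let $\eta>0$ be a sufficiently small absolute
constant. The lemma shows that the number of $z\in\cZ$ for which $f(z)$ has no
prime factor $p<Z^\eta$ with $p\nmid30m$ is at least
\[
\frac{X}{2}\prod_{\substack{p<Z^\eta\\ p\nmid 30m}}\left(1-\frac{\omega(p)}{p}\right)
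-O\left(L^2Z^{19/20}\right)\gg\frac{X}{L^3}.
\]

From these $z$ we discard two kinds. The first consists of those for which some
prime $p\mid M$ divides $k$. Then $p^2\mid f(z)$, so $cz^3\equiv N\pmod{p^2}$,
and $z$ lies in one of three classes modulo $p^2$. By Lemma~\ref{lem:equi}, with
$M'=M/p$ and $q=p^2$, the number discarded is at most
\[
\sum_{p\mid M}\left(\frac{X}{p}+O(Z^{9/10})\right)\ll\frac{X}{L^{19}}+LZ^{9/10}.
\]
The second kind consists of those for which $k$ is divisible by some $p\in\cE$
with $p\ge Z^\eta$. Such a prime does not divide $30m$, because it exceeds $G$
and $2L^{20}$ and differs from $\varpi$. By \eqref{eqn:level} the number
discarded is
\[
\ll\#\cE\cdot\left(XZ^{-\eta}+Z^{9/10}\right).
\]
Both quantities are $o(X/L^3)$, so some $z$ survives.

For this $z$, let $p$ be a prime that divides $k$ but not $2K$. Then $p\nmid30$,
as $15\mid K$. Also $p\nmid G$, as $k\equiv K\pmod G$, and $p\nmid M$ by
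construction. So either $p=\varpi$ or $p\nmid30m$. In both cases $p\ge Z^\eta$
and $p\notin\cE$. Since $k<N$, there are at most $L/(\eta\log Z)\ll\ell$ such
primes.
\end{proof}

\section{Completing the Proofs of the Theorems}\label{sec:proof}

\begin{proof}[Proof of Theorems~\ref{thm:full} and~\ref{thm:main}]
Let $c$ be any suitable coefficient; there is one by Lemma~\ref{lem:suitable}.
Take $p_0$ and $Q$ from Proposition~\ref{prop:saturate}, then $P$, $K$ and $\cA$
from Proposition~\ref{prop:family}, and then $\cE$ from
Proposition~\ref{prop:bad}. Let $G=PQ$. Its prime factors are $\equiv2\pmod 3$
and do not divide $10N$, and $\log G\ll L/\ell^3$. Thus
Proposition~\ref{prop:roots} applies, and yields $z$, $m$, $k$ satisfying
\eqref{eqn:setup}.

Let $p_1,\dotsc,p_r$ be the primes that divide $k$ but not $2K$. Then
$r\ll\ell$, none of the $p_i$ belongs to $\cE$, and their product is at most
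$k<N$. None of them divides $2P$, since $k\equiv K\pmod P$. By
Proposition~\ref{prop:bad} there is some $\alpha\in\cA$ for which
$(a,d)=(a_\alpha,d_\alpha)$ satisfies (iv).

The field $\Q(\sqrt{-ad})$ has discriminant $-4ad$. This is coprime to $3p_0$,
and $4ad\le4K^2\le\exp(\ell^4)$. So (v) holds by
Proposition~\ref{prop:saturate}. Proposition~\ref{prop:criterion} now gives a
representation \eqref{eqn:main} in which $5\mid x_3$, $d\mid x_4$, $d\mid x_5$
and $d\le K\le\exp(10\ell^3)$. This proves Theorem~\ref{thm:main}. The
divisibility conditions make each of $cx_3^3$, $dx_4^3$ and $dx_5^3$ cube-full,
and Theorem~\ref{thm:full} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
The argument just given works for any suitable $c$, so we need only show that
$c=1$ is suitable. This is clear if $N$ is a perfect cube. Otherwise, let $\chi$
be a cubic Hecke character of $\Q(\sqrt{-3})$ attached to the extension obtained
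by adjoining $\sqrt[3]{N}$. Its conductor has norm $N^{O(1)}$. By (Z) and the
explicit formula,
\[
\sum_{\Nm\fq\le x}\chi(\fq)\log\Nm\fq\ll x^{7/8}(\log Nx)^2,
\]
where $\fq$ runs over prime ideals. For $L^{20}\le x\le2L^{20}$ the right-hand
side is $o(x)$. Thus $\chi(\fq)=1$ for a proportion $1/3+o(1)$ of the prime
ideals with norm in $(L^{20},2L^{20}]$. It follows that $N$ is a non-zero cube
modulo $\gg L^{20}/\ell$ primes $p\equiv1\pmod 3$ in this interval, as required.
\end{proof}

\noindent\textbf{Remark.}
The coefficient $d$ is what gives the equation $a^3+d=K$ the many solutions
found in Section~\ref{sec:family}. For a sum of five genuine cubes, $d$ would
itself have to be a cube. The available quadratic forms would then come from
integral points on the curve $X^3+Y^3=K$, and too few such points are known for
the argument of Section~\ref{sec:bad} to apply.

\end{document}
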